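\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbf H}
\newcommand{\LL}{\mathbb L}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}

\title[Order two knots with large four-genus]{Order two knots with trivial Alexander polynomial and large four-genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct strongly negative amphichiral knots with Alexander polynomial one and arbitrarily large smooth 4-genus. In particular, such knots generate a subgroup of the smooth concordance group isomorphic to $\Z_2^\infty$. The obstruction is a Fr\o yshov type inequality for indefinite spin cobordisms, which we prove by applying Morava $K$-theory to the Seiberg--Witten Floer homotopy type.
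\end{abstract}

\maketitle

\section{Introduction}

Amphichirality is the basic source of torsion in the knot concordance group. A knot is \emph{strongly negative amphichiral} if some orientation-reversing involution of $S^3$ preserves it and reverses its orientation. Such a knot has order at most two, and it is slice in a rational homology ball \cite{Ka}. It is difficult to show that it is not slice, and more difficult to bound its 4-genus from below, since every integer-valued concordance homomorphism vanishes on it.

Miller \cite{Mi} found strongly negative amphichiral knots of arbitrarily large 4-genus. Her obstruction is topological, so her knots are not topologically slice. Hedden, Kim, and Livingston \cite{HKL} found topologically slice knots of smooth order two. They compare correction terms in different spin$^c$ structures on a branched cover, which requires a nontrivial Alexander polynomial. Boyle and Chen \cite{BC} gave non-slice strongly negative amphichiral knots of determinant one. Knots with Alexander polynomial one, which are topologically slice by Freedman's theorem \cite{FQ}, are out of reach of these methods. To our knowledge, none of them was known to have order two.

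In this article we show that such knots exist, and that they can be arbitrarily far from slice. All manifolds and surfaces are smooth, compact, and oriented.

\begin{thm}\label{thm:main}
For every $m\geq0$ there is a strongly negative amphichiral knot $K\subset S^3$ with $\Delta_K=1$ and $g_4(K)>m$. Moreover, if $X$ is any closed simply connected spin $4$-manifold with $b_2(X)\le m$, then $K$ bounds no connected null-homologous surface of genus at most $m$ in $X\smallsetminus\mathring B^4$.
\end{thm}

Thus a knot can be topologically slice, rationally slice, and of order two, and still have large smooth 4-genus. These knots represent infinitely many concordance classes of order two, so we obtain the following.

\begin{cor}
Knots with Alexander polynomial one generate a subgroup of the smooth concordance group that contains $\Z_2^\infty$.\qed
\end{cor}

We deduce Theorem~\ref{thm:main} from a statement about the 4-fold cyclic branched cover $\Sigma_4(K)$, which is an integral homology sphere when $\Delta_K=1$.

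\begin{thm}\label{thm:cover}
For every $m\geq0$ there is a strongly negative amphichiral knot $K$ with $\Delta_K=1$ such that $\Sigma_4(K)$ bounds no spin $4$-manifold with $b_2\le m$.
\end{thm}

The symmetry of $K$ lifts to an orientation-reversing diffeomorphism of $\Sigma_4(K)$, so $\Sigma_4(K)\#\Sigma_4(K)$ bounds a homology ball. Branched covers of amphichiral knots have long been candidates for torsion in the homology cobordism group $\Theta^3_\Z$ (see \cite{Ho}). Another natural family of candidates was shown to have trivial involutive invariants in \cite{HSZ}. Theorem~\ref{thm:cover} gives torsion, and shows in addition that the torsion is unbounded in the following sense.

\begin{cor}
For every $m$ there is a class of order two in $\Theta^3_\Z$ with no representative that bounds a spin $4$-manifold with $b_2\le m$.\qed
\end{cor}

Our knots come from a uniform approximation argument, and we do not give diagrams for them. The method says nothing about torsion of order other than two.

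The plan of the proof is taken from Kang, Park, and Taniguchi \cite{KPT}. They combine a Fr\o yshov type inequality, formulated in the Borel cohomology of a finite cyclic group, with a Heegaard Floer computation. Our cyclic group is $\Z_4\subset\mathrm{Pin}(2)$. It acts on the Seiberg--Witten equations, so no symmetry needs to extend over the filling. The steps are as follows.

\begin{itemize}
\item In Section~\ref{sec:surgery} we show that the Heegaard Floer homology of a surgery on a link is approximated by the homology of the superlevel sets of an explicit function. The error does not depend on the framings. This is a coarse version of lattice homology \cite{Ne} for arbitrary links. The cubical picture of the link surgery formula appears in \cite{GN}, and the notion of approximation is interleaving from persistent homology \cite{CCGGO}.

\item In Section~\ref{sec:ineq} we bound $b^+$ of a spin cobordism from below in terms of the $\F[U]$-modules $HF^-$ of its ends. Earlier inequalities for indefinite spin cobordisms use $\mathrm{Pin}(2)$-equivariant homology, which requires $b^+\le2$ \cite{Li}, or $K$-theory \cite{Fu,Ma14}. We use a truncated Morava $K$-theory. The resulting estimate is close in spirit to Stoffregen's comparison of the Manolescu and Fr\o yshov invariants of connected sums \cite{St}.

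\item In Section~\ref{sec:knots} we construct knots for which the function attached to $\Sigma_4(K)$ approximates a prescribed periodic function on $\R^N$. This function changes sign under a linear map of order eight.

\item In Section~\ref{sec:proof} we choose the function to be large on an ellipsoid of dimension $\frac34N-1$. A small spin filling of $\Sigma_4(K)$ then produces a cobordism with $b^+$ close to $\frac12N$. Our inequality forces $b^+$ to be close to $\frac34N$, which is a contradiction.
\end{itemize}

\begin{rem}
We use no result of \cite{KPT}. In fact, the extension statement in Section~3 of its September 2024 version fails as written. It asserts that a trivial boundary Dehn twist yields a homotopy coherent $\Z_p$-action with trivial monodromy. Consider the Hopf action on the boundary of $T^4\smallsetminus\mathring B^4$, whose Dehn twist is trivial because $\pi_1(SU(2))=1$. An extension would give a $T^4$-bundle over $B\Z_p$ with a section $s$ whose normal Euler class is nonzero mod $p$, where $p$ is odd. The mod $p$ cohomology of this bundle is an exterior algebra over $H^*(B\Z_p)$ on classes $x_1,\dots,x_4$ with $s^*x_i=0$. The Thom class of $s$ is killed by every $x_i$, so it is a multiple of $x_1x_2x_3x_4$. Hence the Euler class vanishes, a contradiction.
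\end{rem}

\section{Link surgeries and superlevel sets}\label{sec:surgery}

\subsection{The approximation theorem}
Let $\F=\Z_2$. We work with $\mathbb Q$-graded $\F[U]$-modules, where $\deg U=-2$, and torsion always means $U$-torsion. Two such modules are \emph{$c$-close} if there are homogeneous homomorphisms in both directions, with degrees of absolute value at most $c$, whose two composites both equal $U^k$ for some $k\le c$. Closeness is transitive, with the constants added.

For a continuous function $f\colon\R^r\to\R$, put
\[
\HH(f)=\bigoplus_{t\in\Z}\ \bigoplus_k H_k^{BM}(\{f\ge t\};\F).
\]
Here Borel--Moore homology is the dual of compactly supported \v Cech cohomology. The summand $(t,k)$ has degree $2t+k$, and $U$ is induced by the inclusion $\{f\ge t\}\subset\{f\ge t-1\}$. If $|f-f'|\le c$ for an integer $c$, then $\HH(f)$ and $\HH(f')$ are $2c$-close.

\begin{lem}\label{lem:elim}
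Let $F(u,y)$ be continuous on $\R^k\times\R$, let $\lambda(u)$ be linear, and let $a\ne0$. Set
\[
f(u,y,z)=F(u,y)+az\,(y-\lambda(u)).
\]
Then $\HH(f)\cong\HH\big(F(u,\lambda(u))\big)$, up to a shift of degree by one.
\end{lem}

\begin{proof}
The part of $\{f\ge t\}$ where $y=\lambda(u)$ is closed and equals $\{F(u,\lambda(u))\ge t\}\times\R$. Its complement is homeomorphic to $\{(u,y):y\neq\lambda(u)\}\times[0,\infty)$, which has no compactly supported cohomology. The resulting isomorphisms are natural in $t$.
\end{proof}

Let $\psi\colon\R\to\R$ be the function that equals $t^2/2$ at the integers and is affine between consecutive integers. For a framed oriented link with linking matrix $\Lambda$, define
\[
f_\Lambda(\alpha)=\sum_i\Lambda_{ii}\,\psi(\alpha_i)+\sum_{i<k}\Lambda_{ik}\,\alpha_i\alpha_k .
\]
On $\Z^r$, this agrees with $q(\alpha)=\frac12\alpha^T\Lambda\alpha$.

\begin{thm}\label{thm:approx}
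For every oriented link $L\subset S^3$ there is a constant $c(L)$ with the following property. Give $L$ any even framings with $\det\Lambda\neq0$, and let $\mathfrak s$ be the spin structure that extends over the trace. Then $HF^-(S^3_\Lambda(L),\mathfrak s)$, with its absolute grading, is $c(L)$-close to $\HH(f_\Lambda)$.
\end{thm}

\subsection{Complexes over the cubical lattice}
Decompose $\R^r$ into unit cubes of all dimensions. For a cube $\sigma$, let $w(\sigma)$ be the minimum of $q$ on its vertices. Products over cubes are always taken degree by degree. Define
\[
\LL=\prod_\sigma\F[U]\,e_\sigma,\qquad \deg e_\sigma=2w(\sigma)+\dim\sigma,\qquad
\partial e_\sigma=\sum_{\tau\text{ a facet of }\sigma}U^{w(\tau)-w(\sigma)}e_\tau .
\]

\begin{lem}\label{lem:cubes}
Let $C=\prod_\sigma C_\sigma$ be a graded complex in which each $C_\sigma$ is free over $\F[U]$ and bounded above. Suppose that its differential is $d+\delta$, where $d$ preserves each $C_\sigma$, and $\delta$ maps $C_\sigma$ into the sum of the $C_\tau$ over the proper faces $\tau$ of $\sigma$. Assume the following.
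\begin{enumerate}
\item Each $H_*(C_\sigma,d)$ is finitely generated of rank one, and its torsion is killed by $U^c$. The top degree of a non-torsion class is within $c$ of $2w(\sigma)$.
\item For each facet $\tau$ of $\sigma$, the component $C_\sigma\to C_\tau$ of $\delta$ is an isomorphism on homology after inverting $U$.
\end{enumerate}
Then $H_*(C)$ and $H_*(\LL)$ are $c'$-close, where $c'$ depends only on $c$ and $r$.
\end{lem}

\begin{proof}
By (2), the non-torsion classes of $C_\sigma$ have degree $\eta+\dim\sigma$ modulo $2$, for some $\eta\in[0,2)$ independent of $\sigma$. Shift $\LL$ by $\eta$. Invert $U$ in every factor of $C$ and of $\LL$. Call a homogeneous operator \emph{controlled} if it maps the factor of each cube into the factors of its faces, and if it preserves the unlocalized complexes after multiplication by a power of $U$ that depends only on $c$ and $r$. It is enough to find a chain homotopy equivalence between the localized complexes in which all maps and homotopies are controlled.

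By (1), $C_\sigma$ is a direct sum of one copy of $\F[U]$ and of complexes $\F[U]\xrightarrow{U^k}\F[U]$ with $0\le k\le c$. This gives a controlled deformation retraction $(i,p,h)$ of $(U^{-1}C,d)$ onto $(U^{-1}\LL,0)$, defined cube by cube. Apply the homological perturbation lemma to $\delta$. We get a deformation retraction of $(U^{-1}C,d+\delta)$ onto $(U^{-1}\LL,\partial')$, given by
\[
\sum_k(h\delta)^ki,\qquad\sum_kp(\delta h)^k,\qquad\sum_k(h\delta)^kh,\qquad\partial'=\sum_kp\delta(h\delta)^ki .
\]
Since $\delta$ lowers the dimension of cubes, only terms with $k\le r$ occur. So these operators are controlled. By (2) and the grading,
\[
\partial'=\partial+\partial_3+\partial_5+\cdots,
\]
where $\partial_k$ maps each cube to its faces of codimension $k$.

It remains to conjugate $\partial'$ to $\partial$. The powers of $U$ are determined by the grading, so we may set $U=1$. Let $\partial_k$ be the first nonzero correction. Then $\partial\partial_k=\partial_k\partial$. For a $k$-cube $\sigma$, let $a(\sigma)\in\F$ be the sum of the coefficients of the $0$-chain $\partial_ke_\sigma$. Then $a$ is a cellular cocycle on $\R^r$, so it is the coboundary of a cochain $b$.

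Define an operator $\theta$ that lowers dimension by $k-1$ as follows. It vanishes on cubes of dimension less than $k-1$. On a $(k-1)$-cube $\tau$, it is $b(\tau)$ times a vertex of $\tau$. On a larger cube $\sigma$, the chain $\partial_ke_\sigma+\theta\partial e_\sigma$ is, by induction, a reduced cycle in the closed cube $\sigma$. We let $\theta e_\sigma$ be a chain in $\sigma$ that it bounds.

Now $\partial\theta+\theta\partial=\partial_k$, so conjugation by $1+\theta$ removes $\partial_k$ and changes only the later corrections. This process stops after at most $r$ steps. The conjugating operator and its inverse are controlled. Indeed, a degree zero operator can send $e_\sigma$ to $U^je_\tau$, for a face $\tau$ of $\sigma$, only if $j\ge w(\tau)-w(\sigma)-r/2\ge-r/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:approx}}
We apply Lemma~\ref{lem:cubes} twice. In this proof, $O(1)$ denotes a quantity bounded in terms of $L$, independently of the framings.

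We first recall the link surgery formula \cite[Theorem 1.1]{MO}. Fix a basic complete system of hyperboxes for $L$; it does not depend on the framings. The completion of $HF^-(S^3_\Lambda(L))$ is the homology of a complex with one factor $C(J,s)$ for each $J\subset\{1,\dots,r\}$ and each $s$ in the Alexander lattice. The completion does not change the individual graded pieces. We use the following properties.

\begin{enumerate}
\item[(a)] The factor $C(J,s)$ is a generalized Floer complex of the sublink obtained by deleting the components in $J$. Up to a grading shift, only finitely many such complexes occur. The homology of each is that of a large surgery on the sublink \cite[Theorem 12.1]{MO}, so it has rank one over $\F[U]$.

\item[(b)] The differential maps $C(J,s)$ to the factors $C(J\sqcup J',\,s+\sum_{i\in J''}\Lambda_i)$ with $J''\subset J'$, where $\Lambda_i$ is the $i$th row of $\Lambda$. When $|J'|=1$, the map multiplies generators by powers of $U_i$ and then applies a homotopy equivalence. It is therefore an isomorphism on homology after inverting $U$.

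\item[(c)] The index $s$ corresponds to the spin$^c$ structure on the trace with $c_1=\sum_i\Lambda_i-2s$. The isomorphism preserves absolute gradings if $C(J,s)$ is graded by
\[
\operatorname{gr}_{\mathbf w}+\tfrac14(c_1^2-2\chi-3\sigma)+r-|J|,
\]
where $\chi$ and $\sigma$ are the Euler characteristic and signature of the surgery cobordism \cite[Section 10]{Ze}. A generator $\mathbf x$ has $\operatorname{gr}_{\mathbf w}=M(\mathbf x)-2\sum_{i\notin J}\max(A_i(\mathbf x)-s_i,0)+O(1)$.
\end{enumerate}

The summand for $\mathfrak s$ consists of the indices $s=\Lambda\alpha+\frac12\sum_i\Lambda_i$ with $\alpha\in\Z^r$. For these, $c_1^2/4=2q(\alpha)$. Assign $C(J,s)$ to the cube $\alpha+[0,1]^{J^c}$. By (b), the differential maps each cube to its faces, and hypothesis (2) holds. By (c), all generators of $C(J,s)$ have degree
\[
2q(\alpha)+2\sum_{i\notin J}\min(s_i,0)+O(1).
\]
For $\epsilon\in\{0,1\}^r$ we have $q(\alpha+\epsilon)=q(\alpha)+\sum_i\epsilon_is_i+O(1)$. So the displayed degree is $2w+O(1)$, where $w$ is the weight of the cube. Together with (a), this gives hypothesis (1). Hence $HF^-(S^3_\Lambda(L),\mathfrak s)$ is $O(1)$-close to $H_*(\LL)$.

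Next, triangulate $\R^r$ by subdividing the cubes without adding vertices, and let $f'$ be the piecewise linear interpolation of $q$. On each cube, $f_\Lambda$ is within $\sum_{i<k}|\Lambda_{ik}|$ of an affine function $\lambda$ that is integral on the vertices. In particular, $|f'-f_\Lambda|=O(1)$.

Define a complex $C'$ by the same formulas as $\LL$, with simplices in place of cubes. The set $\{f'\ge t\}$ properly deformation retracts onto the subcomplex spanned by its vertices, so $H_*(C')=\HH(f')$. Let $C'_\sigma$ be spanned by the simplices whose interiors lie in the interior of $\sigma$. Hypothesis (2) holds, because after inverting $U$ the maps in question are the cellular boundary maps.

To check (1), replace $q$ by $\lambda$ on $\sigma$. This changes all weights by $O(1)$, so it changes $H_*(C'_\sigma)$ to an $O(1)$-close module. The new module is
\[
\bigoplus_tH_*\big(\sigma\cap\{\lambda\ge t\},\ \partial\sigma\cap\{\lambda\ge t\}\big).
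\]
The summand is $\F$, in dimension $\dim\sigma$, when $t\le\min_\sigma\lambda$. For larger $t$ it is zero, as one sees by pushing along the gradient of $\lambda$. This proves (1). So $H_*(\LL)$ is $O(1)$-close to $\HH(f')$, and hence to $\HH(f_\Lambda)$.\qed

\section{A Fr\o yshov type inequality from Morava $K$-theory}\label{sec:ineq}

In this section, 3-manifolds are rational homology spheres with spin structures, which we omit from the notation. We write $d(Y)$ for the correction term. The top degree of a non-torsion class in $HF^-(Y)$ is $d(Y)-2$.

\begin{thm}\label{thm:ineq}
For every $b$ there is a constant $c(b)$ with the following property. Let $W$ be a spin cobordism from $Y_1$ to $Y_2$ with $b_1(W)=0$ and $b_2(W)\le b$. Let $D\in\R$, and let $\varepsilon_1,\varepsilon_2$ be positive integers such that
\begin{enumerate}
\item $U^{\varepsilon_1}$ kills every torsion class of degree at least $D$ in $HF^-(Y_1)$, and
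\item $U^{\varepsilon_2}$ kills every class of degree at least $D$ in $HF^-(Y_2)$.
\end{enumerate}
Then
\[
d(Y_1)\le D+2\,(b^+(W)+3)(\varepsilon_1+\varepsilon_2)+c(b).
\]
\end{thm}

\subsection{Review of the Floer homotopy type}
Let $G=\mathrm{Pin}(2)$, with its sign representation $\widetilde\R$ and its quaternionic representation $\mathbb H$. Manolescu's $SWF(Y)$ is a formal desuspension of a finite pointed $G$-CW complex $A$. The fixed set $A^{S^1}$ is $G$-homotopy equivalent to a sphere $(\widetilde\R^k)^+$, and $G$ acts freely outside it \cite{Ma16}.

A spin cobordism $W$ from $Y$ to $Y'$ with $b_1(W)=0$ induces a stable $G$-map
\[
\Sigma^{-\frac{\sigma(W)}{16}\mathbb H}\,SWF(Y)\longrightarrow\Sigma^{b^+(W)\widetilde\R}\,SWF(Y').
\]
Up to $G$-homotopy equivalences of spheres, its restriction to the $S^1$-fixed sets is induced by a linear inclusion of codimension $b^+(W)$ \cite{Ma16,Ma14,Kh}.

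Finally, $\widetilde H^{S^1}_*(SWF(Y);\F)\cong HF^+_*(Y)$ as absolutely graded $\F[U]$-modules. This combines \cite{LM} with \cite{KLT} (or \cite{CGH,Ta}), and with \cite{HR,Cr} for the gradings. By duality,
\begin{equation}\label{eq:HF}
\widetilde H^i_{S^1}(SWF(-Y);\F)\cong HF^-_{-i-2}(Y).
\end{equation}

\subsection{A truncated Morava $K$-theory}
Let $\Gamma=\langle j\rangle\cong\Z_4$ be the subgroup of $G$ generated by $j$, and let $\mathcal L$ be the character $j\mapsto i$. In $MU^2(B\Gamma)$, put
\[
\sx=c_1(\mathcal L),\qquad\sy=c_1(\mathcal L^2)=[2](\sx).
\]
The class $\sy$ is the Euler class of $\widetilde\R^2\cong\mathcal L^2$.

Fix $s\ge1$, and choose $h$ with $2^h\ge s$. Connective Morava $K$-theory $k(h)$ at the prime $2$ is an $MU$-module \cite{EKMM}. Its coefficient ring is $\F[v]$, where $|v|=2^{h+1}-2$. Its 2-series is $[2](\sx)=v\sx^{2^h}+\cdots$, where the omitted terms are multiples of $v^2\sx^{2^h}$. Let $E$ be the Postnikov truncation of this $MU$-module with $E_*=\F[v]/(v^s)$. We write $\widetilde E^*_\Gamma$ for reduced Borel cohomology.

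\begin{lem}\label{lem:nonzero}
If $k<s$, then $\sy^k\sx^J\neq0$ in $E^*(B\Gamma)$ for every $J\ge0$.
\end{lem}

\begin{proof}
The series $[4](\sx)=[2](\sy)$ is divisible by $v^{2^h+1}$, so it vanishes over $E_*$. By the Gysin sequence of the circle bundle $B\Gamma\to\mathbb{CP}^\infty$, the module $E^*[[\sx]]$ injects into $E^*(B\Gamma)$. In that module, $\sy^k\equiv v^k\sx^{k2^h}$ modulo $v^{k+1}$.
\end{proof}

\begin{lem}\label{lem:kill}
Let $A$ be a finite pointed $G$-CW complex. Suppose that $U^\varepsilon$ kills $\widetilde H^i_{S^1}(A;\F)$ whenever $i_0\le i\le i_1$. Then $\sx^{2s\varepsilon}$ kills $\widetilde E^i_\Gamma(A)$ whenever
\[
i_0+1\le i\le i_1-4s\varepsilon-s|v|.
\]
\end{lem}

\begin{proof}
Let $\Z_2=\Gamma\cap S^1$. The classes $U$ and $\sx$ have the same restriction to $H^2(B\Z_2;\F)$. By the Leray--Hirsch theorem,
\[
\widetilde H^*_{\Z_2}(A)\cong\widetilde H^*_{S^1}(A)\oplus\widetilde H^{*-1}_{S^1}(A)
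\]
as $\F[U]$-modules. So $\sx^\varepsilon$ kills $\widetilde H^i_{\Z_2}(A)$ for $i_0+1\le i\le i_1$.

Let $a$ be the generator of $H^1(B\Gamma;\F)$. It satisfies $a^2=0$. By the Gysin sequence of the double cover, the kernel of the restriction from $\Gamma$ to $\Z_2$ is the image of $a$. Take $\eta\in\widetilde H^i_\Gamma(A)$ with $i_0+1\le i\le i_1-2\varepsilon$. Then $\sx^\varepsilon\eta=a\eta'$ and $\sx^\varepsilon\eta'=a\eta''$ for some $\eta'$ and $\eta''$. Hence $\sx^{2\varepsilon}\eta=0$.

The Postnikov tower of $E$ gives an $s$-step filtration of $\widetilde E^i_\Gamma(A)$ that is compatible with $\sx$. Its layers are subquotients of $\widetilde H^{i+k|v|}_\Gamma(A)$ for $0\le k<s$. In the stated range, each multiplication by $\sx^{2\varepsilon}$ moves a class one step down this filtration.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ineq}}
After summing $W$ with $S^2\times S^2$ if necessary, its $b^+$ is an even number $2k$. Put $s=k+1$, so that $2s\le b^+(W)+3$ for the original $W$. In this proof, $O(1)$ denotes a quantity bounded in terms of $b$.

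View $W$ as a cobordism from $-Y_2$ to $-Y_1$. After suspending, we obtain a $G$-map $\Psi\colon A_2\to A_1$, where $A_l$ represents $SWF(-Y_l)$. We may suspend so that the fixed sphere $S_2\subset A_2$ comes from an even number of copies of $\widetilde\R$. Then the same holds for $S_1\subset A_1$, and both spheres have $\Gamma$-equivariant $MU$-Thom classes $\tau_1,\tau_2$. The restriction of $\Psi$ to the fixed spheres pulls $\tau_1$ back to a unit multiple of $\sy^k\tau_2$.

By \eqref{eq:HF}, we have $\widetilde H^i_{S^1}(A_l)\cong HF^-_{n_l-i}(Y_l)$, where $n_1-n_2=O(1)$. Put
\[
i_0=n_1-d(Y_1)+2,\qquad i_1=n_1-D.
\]
Suppose that $i_1-i_0$ exceeds $4s(\varepsilon_1+\varepsilon_2)$ by a sufficiently large constant depending on $b$. We will reach a contradiction, which proves the theorem.

By localization, the kernel of $\widetilde H^*_{S^1}(A_1)\to\widetilde H^*_{S^1}(S_1)$ is the torsion submodule. This map is onto in degrees at least $i_0$. Therefore, in degrees at least $i_0+1$, the module $\widetilde H^*_{S^1}(A_1/S_1)$ is the torsion submodule of $\widetilde H^*_{S^1}(A_1)$. By hypothesis (1), it is killed by $U^{\varepsilon_1}$ in degrees $i_0+1\le i\le i_1$.

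Choose $J\ge0$ so that $\sx^J\tau_1\in\widetilde E^*_\Gamma(S_1)$ has degree $i_0+1$ or $i_0+2$. By Lemma~\ref{lem:kill}, its coboundary in $\widetilde E^*_\Gamma(A_1/S_1)$ is killed by $\sx^{2s\varepsilon_1}$. So $\sx^{J+2s\varepsilon_1}\tau_1$ extends to a class
\[
\xi\in\widetilde E^*_\Gamma(A_1),\qquad\deg\xi\le i_0+2+4s\varepsilon_1 .
\]

By hypothesis (2), $U^{\varepsilon_2}$ kills $\widetilde H^i_{S^1}(A_2)$ for all $i\le i_1-O(1)$. Lemma~\ref{lem:kill} then gives $\sx^{2s\varepsilon_2}\Psi^*\xi=0$. Restricting to $S_2$ and applying the Thom isomorphism, we find
\[
\sy^k\,\sx^{J+2s(\varepsilon_1+\varepsilon_2)}=0\quad\text{in }E^*(B\Gamma).
\]
This contradicts Lemma~\ref{lem:nonzero}.\qed

\section{Amphichiral knots and periodic functions}\label{sec:knots}

\subsection{Periodic functions}
Let $\|t\|$ be the distance from $t$ to $\Z$. A direct check gives
\begin{equation}\label{eq:wave}
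\|t\|=4\psi(t)-\psi(2t).
\end{equation}
A \emph{wave sum} on $\R^N$ is a finite sum $\sum_jb_j\|\ell_j(u)\|$, where $b_j\in\mathbb Q$ and each $\ell_j$ is an integral linear form.

\begin{lem}\label{lem:dense}
Every continuous, even, $\Z^N$-periodic function on $\R^N$ is a uniform limit of functions of the form (constant) $+$ (wave sum).
\end{lem}

\begin{proof}
We have $\frac{\pi^2}2(\frac14-\|t\|)=\sum_{k\text{ odd}}k^{-2}\cos2\pi kt$. M\"obius inversion gives the uniformly convergent series
\[
\cos2\pi t=\frac{\pi^2}2\sum_{k\text{ odd}}\frac{\mu(k)}{k^2}\Big(\frac14-\|kt\|\Big).
\]
Constants and the functions $\cos2\pi\ell(u)$ span a dense subspace.
\end{proof}

Suppose that $\Phi(u)=\sum_ja_j\psi(\lambda_j(u))$, where $a_j\in\mathbb Q$ and the forms $\lambda_j$ are integral. For a positive integer $T$, introduce new variables $y_j,z_j$ and set
\[
\Phi^\sharp_T(u,y,z)=\sum_j\Big(\pm z_j\big(y_j-\lambda_j(u)\big)+Ta_j\psi(y_j)\Big).
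\]
The signs will play no role. We only consider $T$ for which every $Ta_j$ is an even integer. Such an expression is part of a function $f_\Lambda$, with one link component for each variable, and $T$ appears only in the framings. By Lemma~\ref{lem:elim}, eliminating the pairs $(y_j,z_j)$ replaces $\Phi^\sharp_T$ with $T\Phi$. At the level of quadratic forms, each pair splits off a hyperbolic plane, and what remains is $\frac T2\sum_ja_j\lambda_j(u)^2$. For a wave sum, expanded by \eqref{eq:wave}, this remainder is zero.

\subsection{The knots}
Fix $n\ge1$ and put $N=8n$. Write $u=(u_0,u_1,u_2,u_3)\in\R^N$ with $u_k\in\R^{2n}$. Let $H$ be the sum of $n$ copies of the quadratic form $(a,b)\mapsto ab$ on $\R^2$, and define
\[
\rho(u_0,u_1,u_2,u_3)=(-u_3,u_0,u_1,u_2),\qquad Q(u)=\frac12\sum_{k=0}^3(-1)^kH(u_k).
\]
Note that $\rho^4=-1$. Given $x=(x_k)_{k\in\Z_8}$ with $x_k\in\R^{2n}$, we use the coordinates
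\[
u_k=x_k-x_{k+4},\qquad v_k=x_k+x_{k+4}\qquad(0\le k\le3).
\]
Then $\sum_{k\in\Z_8}(-1)^kH(x_k)=Q(u)+Q(v)$.

\begin{prop}\label{prop:knots}
Let $P'$ be a wave sum on $\R^N$, and let $P=\sum_{k\in\Z_8}(-1)^kP'\circ\rho^{-k}$. There is a link $L$ with the following property. For every sufficiently divisible $T$, there is a strongly negative amphichiral knot $K_T\subset S^3$ with $\Delta_{K_T}=1$ such that $\Sigma_4(K_T)$ is an even surgery on $L$ with
\[
f_\Lambda=Q(u)+Q(v)+P^\sharp_T(u,y,z).
\]
\end{prop}

\begin{proof}
Write $S^3=(\mathbb C\times\R)\cup\{\infty\}$, and let $O$ be the axis $(\{0\}\times\R)\cup\{\infty\}$. The involution $\iota(w,t)=(-w,-t)$ reverses the orientations of both $S^3$ and $O$. The 4-fold cover branched over $O$ is again $S^3$, and $\iota$ lifts to $\widetilde\iota(w,t)=(e^{\pi i/4}w,-t)$. This lift has order eight and reverses orientation, and its square generates the deck group.

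\emph{The link.} Use \eqref{eq:wave} to write $P'=\sum_ja_j\psi(\lambda_j(u))$. The terms come in pairs $(a_j,\lambda_j)=(4b,\ell)$ and $(-b,2\ell)$. In small disjoint balls missing $O$, place the following positive Hopf links:
\begin{itemize}
\item $n$ Hopf links with both framings zero;
\item for each $j$, a Hopf link whose components $y_j$ and $z_j$ have framings $Ta_j$ and $0$.
\end{itemize}
Choose the balls to be disjoint from their images under $\iota$. Add the images of all these links, with the opposite framings. We call the $2n$ components of the first kind, together with their images, the \emph{base components}.

We now modify each $z_j$, and make the symmetric modification of $\iota z_j$. Take two parallel arcs from $z_j$ to a base component, such that the thin strip between them meets $O$ once and is otherwise disjoint from the link. Push fingers of $z_j$ along the two arcs, and make clasps of opposite signs with the base component. If $O$ is ignored, the clasps cancel across the strip. In the infinite cyclic cover of $S^3\smallsetminus O$, the move changes the equivariant linking number of these two components by $\pm t^k(1-t)$. The sign and the exponent $k$ can be chosen freely by choosing the clasps and the arcs. No other equivariant linking number changes, apart from the one symmetric to it under $\iota$. By general position, all strips and their images can be made disjoint.

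The equivariant linking numbers of $z_j$ with the base components can therefore be any multiples of $1-t$. We choose multiples of $1-t^2$, as follows. In the 4-fold cover, the lifts of the base components form $2n$ free $\widetilde\iota$-orbits, which we label by the variables $x_k$, $k\in\Z_8$. The coefficients of $x_k$ and $x_{k+4}$ in $\lambda_j(u)$ are opposite. So we can arrange that a chosen lift of $z_j$ links these components according to the form $-\lambda_j(u)$. For each pair of terms $(4b,\ell)$ and $(-b,2\ell)$, we take the equivariant linking numbers of the second curve to be exactly twice those of the first.

\emph{The knot.} Let $L_0$ be the resulting link. Ignoring $O$, it is a split union of Hopf links, each with a $0$-framed component. So surgery on $L_0$ gives $S^3$. Let $K_T$ be the image of $O$. The involution $\iota$ preserves the surgery slopes and permutes the components of $L_0$ freely. It therefore extends over the surgery, and $K_T$ is strongly negative amphichiral.

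The equivariant linking matrix of $L_0$ presents the Alexander module of $K_T$ \cite[Section 7C]{Ro}. Let $\Lambda_0$ be its block on the base components, which is constant and unimodular. Consider a pair $(y_j,z_j)$ or its image. Let $a$ be the framing of its $y$-component, and let $\nu(t)$ be the vector of linking numbers of its $z$-component with the base components. Eliminating this pair, whose block has determinant $-1$, adds $a\,\nu(t)\nu(t^{-1})^T$ to $\Lambda_0$. These corrections cancel in pairs, since $4b-b\cdot2^2=0$. Hence $\Delta_{K_T}=1$.

\emph{The cover.} The manifold $\Sigma_4(K_T)$ is surgery on the preimage $L$ of $L_0$, and $L$ does not depend on $T$. Each component of $L_0$ has constant equivariant self-linking, so its lifts have the same framing as it does. Applying $\widetilde\iota$ negates framings and linking numbers. It also shifts the index of $x_k$ by one, so it acts on $u$ by $\rho$. Summing over the eight translates gives the stated formula for $f_\Lambda$.
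\end{proof}

\section{Proof of main results}\label{sec:proof}

Fix $m\geq0$, and put
\[
n=m+5,\qquad N=8n,\qquad e=6n-1,\qquad C=e+2,\qquad\delta=\tfrac1{100}.
\]

\subsection{Choice of the functions}
Consider the $e$-dimensional ellipsoid
\[
\mathcal S=\big\{u\in\R^N:\ u_0=0,\ \ |u_1|^2+2|u_2|^2+3|u_3|^2=\tfrac1{64}\big\}.
\]
We claim that $\mathcal S\cap\rho\mathcal S=\emptyset$. Suppose that $u$ and $\rho u$ both lie in $\mathcal S$. Then $u_0=u_3=0$, and
\[
|u_1|^2+2|u_2|^2=\tfrac1{64}=2|u_1|^2+3|u_2|^2,
\]
which is impossible. Since $\rho^4\mathcal S=\mathcal S$, it follows that $\mathcal S\cup\rho^2\mathcal S$ is disjoint from its image under $\rho$.

Choose a thin closed tubular neighborhood $\mathcal N=-\mathcal N$ of $\mathcal S$ inside the ball of radius $\frac14$. Choose a continuous, $\Z^N$-periodic, $\rho^2$-invariant function $\theta\colon\R^N\to[0,1]$ with $\theta=1$ on $\mathcal N$ and $\theta\cdot(\theta\circ\rho)=0$. Set
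\[
P_0=C\,(\theta-\theta\circ\rho).
\]
This function is even and satisfies $P_0\circ\rho=-P_0$. Also $P_0\ge-C$ everywhere, and $P_0=C$ on $\mathcal N$.

\begin{lem}\label{lem:F}
There is a continuous even function $F_0\le P_0$ on $\R^N$ such that
\begin{enumerate}
\item $F_0+4C|u|^2$ is $\Z^N$-periodic;
\item $\max F_0=e+2$;
\item for every $t>2$, the inclusion $\{F_0\ge t\}\subset\{F_0\ge t-1\}$ is null-homotopic.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $\mathcal S$ linearly with the unit sphere in $\R^{e+1}$, and put $\phi(p)=\sum_{i=0}^e(i+2)p_i^2$. The set $\{\phi\ge t\}$ deformation retracts onto the unit sphere in the coordinates with $i+2\ge t$. If $t>2$ and this set is nonempty, some index satisfies $t-1\le i+2<t$. The sphere can then be coned off inside $\{\phi\ge t-1\}$. So $\phi$ has properties (2) and (3).

Let $\pi\colon\mathcal N\to\mathcal S$ be the projection, and let $r\colon\mathcal N\to[0,1]$ be the radial coordinate. Put $B(u)=-C-4C|u|^2$. For large $R$, the function
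\[
\beta=\max(0,\ \phi\circ\pi-Rr-B)
\]
vanishes near $\partial\mathcal N$, and we extend it by zero. Define
\[
F_0(u)=B(u)+\sum_{k\in\Z^N}\beta(u-k).
\]
Property (1) is clear. On $\mathcal N$ we have $F_0=\max(B,\phi\circ\pi-Rr)\le C$. For $u\in\mathcal N$ and $k\ne0$, we have $|u+k|^2-|u|^2\ge\frac12$, so $F_0(u+k)\le C-2C=-C$. Thus $F_0\le-C$ outside $\mathcal N$, and therefore $F_0\le P_0$ everywhere.

For $t>-C$, the set $\{F_0\ge t\}$ lies in $\mathcal N$ and deformation retracts onto $\{\phi\ge t\}$, compatibly with inclusions. This gives (2) and (3).
\end{proof}

By Lemma~\ref{lem:dense}, there is a wave sum $P'$ that is within $\delta/8$ of $P_0/8$ plus a constant. The constants cancel in the alternating sum $P=\sum_k(-1)^kP'\circ\rho^{-k}$, so
\[
|P-P_0|\le\delta .
\]
Let $K_T$ be the knots given by Proposition~\ref{prop:knots}, and put $Y=\Sigma_4(K_T)$.

The function $\sum_i\psi(u^i)-\frac12|u|^2$ is even and periodic, where $u^1,\dots,u^N$ are the coordinates of $u$. So Lemma~\ref{lem:dense} also gives a constant $\kappa$ and a function
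\[
\Phi=-8C\sum_i\psi(u^i)+(\text{a wave sum})\qquad\text{with}\qquad|\Phi-\kappa-(F_0-P_0)|\le\delta .
\]
Since $F_0\le P_0$, we obtain
\begin{equation}\label{eq:bounds}
\Phi\le\kappa+\delta,\qquad|P+\Phi-\kappa-F_0|\le2\delta .
\end{equation}
All of these choices are independent of $T$. From now on, $T$ is large and sufficiently divisible, and $O(1)$ denotes a quantity bounded independently of $T$.

\subsection{Two auxiliary 3-manifolds}
Choose a link $L_2$, independent of $T$, whose surgery function is $\Phi_T^\sharp(u',y',z')$. Here $u'\in\R^N$ corresponds to $N$ components that are $0$-framed and pairwise unlinked. Let $Y_2$ be the result of the surgery.

Form $L_1$ from the split union of $L$ and $L_2$ by adding $N$ more $0$-framed components, with variables $\eta_1,\dots,\eta_N$. Choose them so that the surgery function is
\[
Q(u)+Q(v)+P^\sharp_T(u,y,z)+\Phi^\sharp_T(u',y',z')+\sum_i\eta_i\,(u'^{\,i}-u^i).
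\]
This is possible because each $u^i$ is an integral linear form in $x$. Let $Y_1$ be the result of this surgery. All framings are even, and we use the spin structures that extend over the traces.

After hyperbolic planes are split off, the quadratic forms of $L$, $L_2$, and $L_1$ become, respectively,
\[
Q(u)+Q(v),\qquad-4CT|u'|^2,\qquad Q(v)+Q(u)-4CT|u|^2 .
\]
These are nondegenerate, with signatures $0$, $-N$, and $-N$. So $Y_1$ and $Y_2$ are rational homology spheres. The handles attached along the $\eta_i$ form a spin cobordism from $Y\#Y_2$ to $Y_1$ with $b_2=N$ and signature zero. Reversing it gives a spin cobordism
\begin{equation}\label{eq:cob}
W_0\colon Y_1\to Y\#Y_2,\qquad b_1(W_0)=0,\qquad b^+(W_0)=b^-(W_0)=4n .
\end{equation}

\begin{lem}\label{lem:compute}
Put $D=2T(\kappa+4)$. For all large $T$, the following hold.
\begin{enumerate}
\item $d(Y_1)\ge2T(\kappa+e+1)$.
\item Every torsion class of degree at least $D$ in $HF^-(Y_1)$ is killed by $U^{\lceil1.1T\rceil}$.
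\item Every class of degree at least $D$ in $HF^-(Y_2)$ is killed by $U^{O(1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
The links $L_1$ and $L_2$ do not depend on $T$. By Theorem~\ref{thm:approx} and Lemma~\ref{lem:elim}, the module $HF^-(Y_2)$ is $O(1)$-close to $\HH(T\Phi)$. By \eqref{eq:bounds}, the latter vanishes in degrees above $2T(\kappa+\delta)+N$. This proves (3).

For $Y_1$, use Lemma~\ref{lem:elim} to eliminate the pairs $(y,z)$ and $(y',z')$, then the pairs $(u',\eta)$, and finally the hyperbolic planes of $Q(v)$. We find that $HF^-(Y_1)$ is $O(1)$-close to $\HH(TF_T)$, where
\[
F_T=P+\Phi+Q/T .
\]
Outside a ball that does not depend on $T$, both $F_0$ and $F_T-\kappa$ are less than $-1$. Inside this ball, $|Q|/T\le\delta$ for large $T$. So \eqref{eq:bounds} gives, for $t\ge0$,
\[
\{F_0\ge t+3\delta\}\subset\{F_T-\kappa\ge t\}\subset\{F_0\ge t-3\delta\}.
\]

All superlevel sets of $F_T$ are compact. Hence the class of a point is non-torsion in $\HH(TF_T)$, and every torsion class lies in reduced homology. The set $\{F_T-\kappa\ge e+1.9\}$ is nonempty, which gives (1).

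By Lemma~\ref{lem:F}(3), for $t\ge3$ the inclusion
\[
\{F_T-\kappa\ge t\}\subset\{F_T-\kappa\ge t-1-6\delta\}
\]
is null-homotopic. So $U^{\lceil1.06T\rceil}$ kills all torsion of $\HH(TF_T)$ in degrees at least $2T(\kappa+3)+N$. Passing to an $O(1)$-close module changes this exponent and this degree by $O(1)$. This proves (2).
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We show that $K_T$ has the required property when $T$ is large. Suppose that $Y=\Sigma_4(K_T)$ bounds a spin 4-manifold $X$ with $b_2(X)\le m$. After surgery on loops, which does not change $b_2$, we may assume that $b_1(X)=0$.

Use $-X$ to cap off the summand $Y$ in \eqref{eq:cob}. This gives a spin cobordism $W$ from $Y_1$ to $Y_2$ with
\[
b_1(W)=0,\qquad b_2(W)\le N+m,\qquad b^+(W)\le4n+m .
\]
Theorem~\ref{thm:ineq} and Lemma~\ref{lem:compute} now yield
\[
2T(\kappa+e+1)\le2T(\kappa+4)+2(4n+m+3)\cdot1.1\,T+O(1),
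\]
where the error term is independent of both $T$ and $X$. If this holds for arbitrarily large $T$, then
\[
6n-4=e-3\le1.1\,(4n+m+3),
\]
that is, $1.6\,n\le1.1\,m+7.3$. This is false for $n=m+5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K$ be the knot given by Theorem~\ref{thm:cover} with $10m$ in place of $m$. Suppose that $K$ bounds a connected null-homologous surface $\Sigma$ of genus $g\le m$ in $X\smallsetminus\mathring B^4$, where $X$ is as in the statement.

The exterior of $\Sigma$ has first homology $\Z$, generated by a meridian. Let $Z$ be the 4-fold cyclic cover of $X\smallsetminus\mathring B^4$ branched over $\Sigma$. Its boundary is the homology sphere $\Sigma_4(K)$. The degree of the cover is a power of two, so the argument of Casson and Gordon \cite{CG} gives $H_1(Z;\F)=0$. Therefore
\[
b_2(Z)=\chi(Z)-1=4b_2(X)+6g\le10m .
\]

The cover of the exterior is spin. It also has a class in $H^1(\,\cdot\,;\F)$ that is nonzero on the lifted meridian, coming from the 8-fold cover. Twisting by this class if necessary, we obtain a spin structure that bounds on the lifted meridian, and hence extends over the branch locus. So $Z$ is spin, which contradicts the choice of $K$. Taking $X=S^4$ gives $g_4(K)>m$.
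\end{proof}

\end{document}
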